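\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{fact}[theorem]{}
\numberwithin{equation}{section}

\newcommand{\Mod}{\mathrm{Mod}(\Sigma)}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\ph}{\varphi}

\begin{document}

\title[Generic Heegaard splittings in every word metric]{Large distance
Heegaard splittings are generic in every word metric}
\author{Claude}
\date{Autonomous unpublished manuscript}


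\begin{abstract}
Fix a genus $g\geq 2$ and any finite generating set of the mapping class group,
and order the closed orientable $3$-manifolds of Heegaard genus at most $g$ by
the length of a shortest gluing word. We prove that, among the homeomorphism
types given by words of length at most $n$, all but an exponentially small
proportion are hyperbolic and have a unique genus $g$ Heegaard surface, whose
distance is at least linear in $n$. The underlying counting theorem holds in
every finitely generated acylindrically hyperbolic group. It also shows that
pseudo-Anosov elements are exponentially generic in every Cayley graph of the
mapping class group.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The main result}

Lustig and Moriah \cite{LM} asked whether Heegaard splittings of large distance
are generic. They proved that this is so for a notion of genericity which comes
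from the Lebesgue measure on the space of projective measured laminations. In
this paper we answer their question by counting.

Let $\Sigma$ be a closed oriented surface of genus $g\geq2$, and fix two
handlebodies $V$ and $W$ with boundary $\Sigma$. A mapping class $\ph\in\Mod$
determines a Heegaard splitting $M(\ph)=V\cup_\Sigma\ph(W)$, whose distance we
denote by $d(\ph)$. Given a finite generating set $S$ of a subgroup
$\Gamma\leq\Mod$, let $B(n)\subset\Gamma$ be the ball of radius $n$ in the word
metric. Let $\cM(n)$ be the set of \emph{homeomorphism types} of the manifolds
$M(\ph)$ with $\ph\in B(n)$.

\medskip
\noindent{\bf Theorem \ref{main}.}
{\it Let $\Gamma$ be $\Mod$, or any finitely generated subgroup which contains a
term of the Johnson filtration. For every finite generating set $S$ of $\Gamma$
there are $C,c>0$ such that for all $n$:
\begin{enumerate}
\item[(a)] At most $Ce^{-cn}\,\#B(n)$ elements $\ph\in B(n)$ satisfy $d(\ph)<cn$.
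\item[(b)] One has $C^{-1}\,\#B(n)\leq\#\cM(n)\leq\#B(n)$.
\item[(c)] With at most $Ce^{-cn}\,\#\cM(n)$ exceptions, a manifold in $\cM(n)$
is hyperbolic, has Heegaard genus $g$, and has up to isotopy only one Heegaard
surface of genus $g$. This surface has distance at least $cn$.
\end{enumerate}}
\medskip

For example, if $g\geq3$, if $V\cup_\Sigma W=S^3$ and if $\Gamma$ is the Torelli
group, then the theorem describes the typical integral homology sphere of genus
$g$.

For the random walk model of Dunfield and Thurston \cite{DT}, linear growth of
the distance is due to Maher \cite{Mah}, and the exponential error bound to
Lubotzky, Maher and Wu \cite{LMW}, see also \cite{MS}. The closest earlier result
is that of Han, Yang and Zou \cite{HYZ}. They prove the analogue of
Theorem~\ref{main} for $\Mod$ when gluing maps are ordered by their displacement
in the Teichm\"uller metric. Wan and Zou \cite{WZ} count braids in order to show
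that hyperbolic manifolds are generic in a Dehn surgery model. We know of no
earlier count of Heegaard splittings for an arbitrary word metric.

\subsection{Genericity by counting}\label{counting}

Two objections to counting are raised in \cite{LM}: the answer may depend on the
way the objects are enumerated, and one object may be counted many times.
Theorem~\ref{main} meets the first because it holds for every word metric. It
meets the second because in (c) each manifold is counted once.

\begin{definition}\label{def-generic}
Let $G$ be a group with a finite generating set $S$. A subset $Z\subset G$ is
\emph{negligible} if there are $C,c>0$ with
$\#(Z\cap B(n))\leq Ce^{-cn}\,\#B(n)$ for all $n$. The complement of a negligible
set is called \emph{exponentially generic}.
\end{definition}

Word metrics have resisted the methods that work for the Teichm\"uller metric.
Those methods, due to Yang \cite{Ya1,Ya2}, need a strongly contracting element.
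Rafi and Verberne \cite{RV} showed that pseudo-Anosov axes can fail to be
strongly contracting in a Cayley graph, and that word geodesics can backtrack in
the curve complex.

The basic test case is Farb's conjecture \cite{Fa} that pseudo-Anosov elements
are generic for every finite generating set. Cumplido and Wiest \cite{CW} showed
that they have positive density. Choi proved exponential genericity for suitably
chosen generating sets \cite{Ch1}. He then proved the conjecture itself
\cite{Ch2} and extended it to acylindrically hyperbolic groups \cite{Ch3}, but
without an exponential rate. We obtain that rate in general. Below $|\ph|$ is the
word length and $\tau(\ph)$ is the stable translation length. The WPD condition
is recalled in \ref{wpd}.

\medskip
\noindent{\bf Theorem \ref{loxodromic}.}
{\it Let $G$ be a finitely generated group which is not virtually cyclic and
which acts on a geodesic hyperbolic space with a loxodromic WPD element. For
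every finite generating set there is $c>0$ such that the elements with
$\tau(\ph)>c|\ph|$ are exponentially generic.}

\begin{corollary}\label{pA}
For every finite generating set, the following are exponentially generic:
\begin{enumerate}
\item[(a)] the pseudo-Anosov elements in $\Mod$;
\item[(b)] the fully irreducible elements in $\mathrm{Out}(F_r)$, for $r\geq3$;
\item[(c)] the Morse elements in a finitely generated acylindrically hyperbolic
group.
\end{enumerate}
\end{corollary}

\subsection{Gates and insertions}

We call a translate of a long segment of a fixed axis a \emph{gate}. Let
$N(\ph)$ be the number of gates, suitably weighted, which lie between a base
point $o$ and $\ph o$. The goal is to show that $N(\ph)$ is generically at least
linear in $|\ph|$.

Suppose that $N(\ph)$ is small. Cut a shortest word for $\ph$ at $k$ places and
insert a gate at each of them. There are $\binom{|\ph|}{k}$ ways to do this. If
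the new element still has few gates, then the insertions can be undone in far
fewer ways, and so elements like $\ph$ are rare. Arguments of this kind go back
to Kesten's pattern theorem \cite{Ke}. In groups they were used by Arzhantseva
and Lysenok \cite{AL} and by Yang \cite{Ya1}, and together with the WPD condition
by Choi \cite{Ch2,Ch3}.

The difficulty is that, because of backtracking, the pieces of the word may
contain many gates which cancel in $\ph$. The new ingredient is
Proposition~\ref{additive}, which says that $N$ is almost additive along word
geodesics. To prove it we write $N$ as the $\ell^1$-norm of a quasi-cocycle. This
quasi-cocycle is a variant of Brooks' counting construction \cite{Br}, in the
spirit of \cite{Ha,HO,BBF}.

\section{Preliminaries}

\begin{fact}\label{growth}
Let $G$ be a group of exponential growth with a finite generating set $S$ and
word metric $d_S$. Since $\#B(n+m)\leq\#B(n)\,\#B(m)$, there is $\omega>0$ such
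that for every $\epsilon>0$
\[
e^{\omega n}\leq\#B(n)\leq C_\epsilon\, e^{(\omega+\epsilon)n}.
\]
Hence a set is negligible if and only if its exponential growth rate is smaller
than $\omega$. In particular, in Definition~\ref{def-generic} it suffices to
bound the number of elements of $Z$ of length exactly $n$, for large $n$. Also,
$B(n/2)$ is an exponentially small proportion of $B(n)$.
\end{fact}

\begin{fact}\label{hyp}
In a metric space $(X,d)$ we write
$(x|y)_p=\frac12\big(d(x,p)+d(y,p)-d(x,y)\big)$. Note that
\begin{equation}\label{sum}
(x|q)_p+(x|p)_q=d(p,q).
\end{equation}
Throughout, $X$ is geodesic and $\delta$-hyperbolic for some $\delta\geq1$, that
is, $(x|z)_p\geq\min\{(x|y)_p,(y|z)_p\}-\delta$ for all points. Let $o\in X$ be a
base point, and for an isometry $\ph$ let $\tau(\ph)=\lim d(o,\ph^jo)/j$. We use
three standard consequences of hyperbolicity.
\begin{enumerate}
\item[(a)] If $(x|y)_p\leq a$ and $(y|z)_p>a+\delta$, then
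$(x|z)_p\leq a+\delta$.
\item[(b)] Every geodesic from $x$ to $y$ passes within $(x|y)_p+2\delta$ of $p$.
\item[(c)] $\tau(\ph)\geq d(o,\ph o)-2(\ph o|\ph^{-1}o)_o-2\delta$.
\end{enumerate}
\end{fact}

\begin{fact}\label{wpd}
Let $G$ act on $X$ by isometries. An element $f$ is \emph{loxodromic} if
$\tau(f)>0$. It is moreover \emph{WPD} if, for every $r$ and all sufficiently
large $\ell$, only finitely many elements of $G$ move both $o$ and $f^\ell o$ by
at most $r$. This property is invariant under conjugation. If $G$ is not
virtually cyclic, then such an $f$ has infinitely many conjugates whose pairs of
fixed points at infinity are mutually disjoint, and $G$ has exponential growth
(see \cite{BFu} and \cite[Section 6]{DGO}).
\end{fact}

\begin{fact}\label{curves}
Let $\cC(\Sigma)$ be the curve graph. The \emph{handlebody set} $\cD(V)$ consists
of the vertices which bound disks in $V$. The distance of the splitting $M(\ph)$
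is $d(\ph)=d(\cD(V),\ph\cD(W))$. We need the following results.
\begin{enumerate}
\item[(a)] The graph $\cC(\Sigma)$ is hyperbolic, and its loxodromic elements are
the pseudo-Anosov classes \cite{MM1}. They are WPD \cite{BFu}.
\item[(b)] There is $Q$ such that every geodesic between two points of a
handlebody set stays within $Q$ of that set \cite{MM2}.
\item[(c)] Let $\widehat\cC(\Sigma)$ be obtained from $\cC(\Sigma)$ by joining any
two vertices which lie in a common handlebody set. This graph is equivariantly
quasi-isometric to the compression body graph, and every term of the Johnson
filtration contains an element which is loxodromic on it \cite{MS}.
\item[(d)] If $d(\ph)\geq3$, then $M(\ph)$ is hyperbolic, by \cite{He} and
geometrization. If $d(\ph)>2g$, then every Heegaard surface of $M(\ph)$ of genus
at most $g$ is isotopic to $\Sigma$ \cite{ST}.
\end{enumerate}
\end{fact}

\section{Gates}\label{gates}

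In Sections \ref{gates} to \ref{sec-lox}, the group $G$ is finitely generated and
not virtually cyclic, it acts on $X$, and $f\in G$ is a loxodromic WPD element.

\subsection{Basics}

Choose four conjugates $f_1,\dots,f_4$ of $f$ with mutually disjoint fixed points
at infinity. Then there is $K\geq\delta$ such that
\begin{equation}\label{indep}
(f_i^{a}o\,|\,f_j^{b}o)_o\leq K-\delta
\qquad\text{for all } i\neq j \text{ and all } a,b\in\mathbb Z .
\end{equation}
We put
\[
A=2K+2\delta,\qquad A'=A+4\delta,\qquad E=A'+\delta .
\]
After this we fix a large integer $\ell$, and write $t_i=f_i^\ell$ and
$\lambda_i=d(o,t_io)$. We require that for each $i$:
\begin{enumerate}
\item[(L1)] $\lambda_i\geq4A'$;
\item[(L2)] only finitely many elements of $G$ move both $o$ and $t_io$ by at
most $4E+1$.
\end{enumerate}
Every sufficiently large $\ell$ will do.

\begin{definition}
A \emph{gate} is a pair $w=(u,i)\in G\times\{1,2,3,4\}$. Its \emph{ends} are
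$w^-=uo$ and $w^+=ut_io$. The group acts on gates by $\ph(u,i)=(\ph u,i)$. We say
that $w$ \emph{leads from $x$ to $y$ with error $a$} if
\[
(x|w^+)_{w^-}\leq a\qquad\text{and}\qquad(y|w^-)_{w^+}\leq a .
\]
Let $\cG(x,y)$ be the set of gates which lead from $x$ to $y$ with error $A$. Let
$\cS(x,y)$ be the set of gates which lead from $x$ to $y$, or from $y$ to $x$,
with error $A'$.
\end{definition}

\begin{lemma}\label{few}
There is $P\geq1$ such that for all $x,y\in X$:
\begin{enumerate}
\item[(a)] Every $w\in\cS(x,y)$ satisfies $(x|y)_{w^\pm}\leq E$.
\item[(b)] For any interval $I$ of length $a$, at most $P(a+1)$ gates
$w\in\cS(x,y)$ have $d(x,w^-)\in I$.
\item[(c)] $\#\cS(x,y)\leq P\,(d(x,y)+1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $w=(u,i)$ lead from $x$ to $y$ with error $A'$. By \eqref{sum} and (L1)
we have $(y|w^+)_{w^-}\geq\lambda_i-A'>A'+\delta$. So \ref{hyp}\,(a) gives
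$(x|y)_{w^-}\leq E$. The other cases are symmetric.

(b) If $(x|y)_p\leq E$, then $(p|y)_x\geq d(x,p)-E$ by \eqref{sum}. For two such
points $p,p'$ we get $(p|p')_x\geq\min\{d(x,p),d(x,p')\}-E-\delta$, that is,
\begin{equation}\label{close}
d(p,p')\leq|d(x,p)-d(x,p')|+2E+2\delta .
\end{equation}
Let $w=(u,i)$ and $v=(u',i)$ both lead from $x$ to $y$ with error $A'$, and assume
$|d(x,w^-)-d(x,v^-)|\leq1$. Since
$d(x,w^+)=d(x,w^-)+\lambda_i-2(x|w^+)_{w^-}$, and likewise for $v$, we have
$|d(x,w^+)-d(x,v^+)|\leq1+2A'$. By \eqref{close}, the element $u^{-1}u'$ moves
both $o$ and $t_io$ by at most $4E+1$. Thus (L2) proves (b) for the gates which
lead from $x$ to $y$. For the others exchange $x$ and $y$, and use that
$d(x,w^-)+d(y,w^-)$ differs from $d(x,y)$ by at most $2E$.

(c) This follows from (b) after enlarging $P$, since $d(x,w^-)\leq d(x,y)+E$.
\end{proof}

\subsection{A quasi-cocycle}

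We write $\|\cdot\|$ for the $\ell^1$-norm of a real function on the set of gates.
The group acts on such functions by $(\ph\zeta)(w)=\zeta(\ph^{-1}w)$.

\begin{proposition}\label{cocycle}
There are a constant $\Lambda$ and, for all $x,y\in X$, a function $\xi(x,y)$ from
the set of gates to $[-1,1]$, such that:
\begin{enumerate}
\item[(a)] $\xi(y,x)=-\xi(x,y)$ and $\xi(\ph x,\ph y)=\ph\,\xi(x,y)$ for
$\ph\in G$;
\item[(b)] $\xi(x,y)$ equals $1$ on $\cG(x,y)$ and vanishes outside $\cS(x,y)$;
\item[(c)] $\|\xi(x,y)+\xi(y,z)-\xi(x,z)\|\leq\Lambda$ for all $x,y,z\in X$.
\end{enumerate}
\end{proposition}

\begin{proof}
A sharp cut-off would not give (c), so we smooth it by means of Frink's chain
construction. For $p\in X$ put $e_p(x,y)=2^{-(x|y)_p/2\delta}$, so that
$e_p(x,z)\leq\sqrt2\max\{e_p(x,y),e_p(y,z)\}$. Let $\rho_p(x,y)$ be the infimum of
$\sum_j e_p(x_{j-1},x_j)$ over all chains $x=x_0,\dots,x_r=y$ with $r\geq1$. Then
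$\rho_p$ is symmetric, satisfies the triangle inequality, and
\[
\tfrac12 e_p\leq\rho_p\leq e_p .
\]
The lower bound follows by induction on $r$. Indeed, a chain of sum $\sigma$
consists of one step and at most two subchains, each of sum at most $\sigma/2$,
so that $e_p(x,y)\leq(\sqrt2)^2\sigma$.

Put $a=2^{-A/2\delta}$. Choose a Lipschitz function $\theta:[0,\infty)\to[0,1]$
which is $0$ on $[0,a/4]$ and $1$ on $[a/2,\infty)$. For a gate $w$ define
\[
\beta_w^-(x)=\theta\big(\rho_{w^-}(x,w^+)\big),\qquad
\beta_w^+(x)=\theta\big(\rho_{w^+}(x,w^-)\big).
\]
Then $\beta_w^-(x)=1$ if $(x|w^+)_{w^-}\leq A$, and $\beta_w^-(x)=0$ if
$(x|w^+)_{w^-}>A'$. The symmetric statements hold for $\beta_w^+$. By \eqref{sum}
and (L1), the functions $\beta^-_w$ and $\beta^+_w$ are never positive at the same
point. Moreover
\begin{equation}\label{lip}
|\beta_w^\pm(x)-\beta_w^\pm(z)|\leq \mathrm{Lip}(\theta)\,e_{w^\pm}(x,z).
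\end{equation}
We set
\[
\xi(x,y)(w)=\beta_w^-(x)\beta_w^+(y)-\beta_w^-(y)\beta_w^+(x).
\]
Statements (a) and (b) are now clear.

For (c) let $\Delta=\xi(x,y)+\xi(y,z)+\xi(z,x)$. This function is supported in
$\cS(x,y)\cup\cS(y,z)\cup\cS(z,x)$, so by symmetry it suffices to bound the sum of
$|\Delta(w)|$ over $w\in\cS(x,y)$. For such a gate put
$s=d(x,w^-)-(y|z)_x$. For every $p\in X$ one has the identity
\[
(x|z)_p-(y|z)_p=d(x,p)-(y|z)_x-(x|y)_p .
\]
For $p=w^\pm$, the right side differs from $s$ by at most
$E'=E+\max_i\lambda_i$, by Lemma~\ref{few}\,(a). Hence $(x|z)_{w^\pm}\geq|s|-E'$
if $s\geq0$, and $(y|z)_{w^\pm}\geq|s|-E'$ if $s\leq0$.

Now $\Delta(w)$ is an affine function of the pair $(\beta_w^-(z),\beta_w^+(z))$,
with coefficients of absolute value at most $1$. It vanishes when $z$ is replaced
by $x$ or by $y$. So \eqref{lip} gives
\[
|\Delta(w)|\leq2\,\mathrm{Lip}(\theta)\,2^{-(|s|-E')/2\delta}.
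\]
By Lemma~\ref{few}\,(b), each unit interval contains the value $s$ for at most
$2P$ gates. Summing a geometric series proves (c).
\end{proof}

\begin{definition}
For $\ph\in G$ we put $N(\ph)=\|\xi(o,\ph o)\|$.
\end{definition}

By Proposition~\ref{cocycle} we have
\begin{equation}\label{N}
\#\cG(o,\ph o)\leq N(\ph)\qquad\text{and}\qquad
N(\ph\psi)\leq N(\ph)+N(\psi)+\Lambda .
\end{equation}

\begin{lemma}\label{agree}
For $y,z\in X$, the sum of $|\xi(o,y)(w)-\xi(o,z)(w)|$ over all gates with
$d(o,w^-)<(y|z)_o-E$ is at most $\Lambda$.
\end{lemma}

\begin{proof}
For these gates $(y|z)_{w^-}\geq(y|z)_o-d(o,w^-)>E$. So $\xi(y,z)(w)=0$ by
Lemma~\ref{few}\,(a), and the claim follows from Proposition~\ref{cocycle}\,(c).
\end{proof}

\section{Gates along word geodesics}

From now on fix a finite generating set $S$ of $G$. We say that a gate $(u,i)$ is
\emph{$R$-close} to a subset of $G$ if $u$ has $d_S$-distance at most $R$ from it.

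\begin{lemma}\label{local}
For every integer $m\geq1$ there is an integer $R_m$ with the following
properties.
\begin{enumerate}
\item[(a)] If $d_S(\gamma,\gamma')\leq m$, then every gate in the support of
$\xi(\gamma o,\gamma'o)$ is $R_m$-close to $\gamma$.
\item[(b)] Given a word geodesic from $1$ to $\ph$, the sum of
$|\xi(o,\ph o)(w)|$ over the gates which are not $R_m$-close to it is at most
$\Lambda|\ph|/m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) holds by equivariance, since $B(m)$ is finite and each $\xi(x,y)$ has
finite support. For (b), cut the geodesic into $\lceil|\ph|/m\rceil$ pieces of
length at most $m$, apply Proposition~\ref{cocycle}\,(c) once for each cut, and
use (a).
\end{proof}

The following is the key step. Distant parts of a word geodesic contribute to
different coordinates of $\xi$, so they cannot cancel each other.

\begin{proposition}\label{additive}
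For every $\epsilon>0$ there is $T_\epsilon$ with the following property. If
$\ph=\ph_0\ph_1\cdots\ph_k$ and $|\ph|=|\ph_0|+\dots+|\ph_k|$, then
\[
\sum_{j=0}^kN(\ph_j)\leq N(\ph)+\epsilon|\ph|+T_\epsilon\,(k+1).
\]
\end{proposition}

\begin{proof}
Choose $m\geq2\Lambda/\epsilon$ and put $R=R_m$. Take a word geodesic from $1$ to
$\ph$ through the $k$ \emph{cut points} $\ph_0\cdots\ph_{j-1}$, where
$1\leq j\leq k$. They divide it into $k+1$ blocks. Subdivide the blocks into
pieces of length between $1$ and $m$, using $q\leq|\ph|/m+k+1$ pieces in all. Let
$1=\gamma_0,\gamma_1,\dots,\gamma_q=\ph$ be the subdivision points. Let $\zeta_j$
be the sum of the functions $\xi(\gamma_{r-1}o,\gamma_ro)$ over the pieces of the
$j$-th block. By Proposition~\ref{cocycle}\,(c),
\begin{equation}\label{blocks}
\sum_jN(\ph_j)\leq\sum_j\|\zeta_j\|+\Lambda q
\qquad\text{and}\qquad
\Big\|\sum_j\zeta_j\Big\|\leq N(\ph)+\Lambda q .
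\end{equation}

Consider a gate $w$. If $\xi(\gamma_{r-1}o,\gamma_ro)(w)\neq0$, then $w$ is
$R$-close to $\gamma_{r-1}$. As the path is geodesic, all these points
$\gamma_{r-1}$ lie on a subpath of length at most $2R$. Hence
$\sum_j|\zeta_j(w)|\leq2R+1$. If $w$ is in the support of two different
$\zeta_j$, then this subpath contains a cut point, and $w$ is $3R$-close to that
cut point. There are at most $4k\,\#B(3R)$ such gates. For every other gate
$\sum_j|\zeta_j(w)|=|\sum_j\zeta_j(w)|$. Therefore
\[
\sum_j\|\zeta_j\|\leq\Big\|\sum_j\zeta_j\Big\|+4k\,(2R+1)\,\#B(3R).
\]
Together with \eqref{blocks} and $2\Lambda q\leq\epsilon|\ph|+2\Lambda(k+1)$, this
proves the claim.
\end{proof}

\section{Density of gates}

The next lemma is a version of the extension lemma of \cite{Ya1} and of the use of
Schottky sets in \cite{Go}.

\begin{lemma}\label{insert}
For any $\ph_0,\dots,\ph_k\in G$ there are indices $i_1,\dots,i_k$ with the
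following property. Put
\[
u_1=\ph_0,\qquad u_{j+1}=u_j\,t_{i_j}\,\ph_j,\qquad \psi=u_{k+1}.
\]
Then the gates $w_j=(u_j,i_j)$, for $1\leq j\leq k$, belong to $\cG(o,\psi o)$,
and the numbers $d(o,w_j^-)$ are strictly increasing.
\end{lemma}

\begin{proof}
Write $p_j=u_jo$ and $q_j=u_jt_{i_j}o$. By \eqref{indep} and hyperbolicity, for
any $x\in X$ at most one index $i$ satisfies $(x|t_io)_o>K$, and at most one
satisfies $(x|t_i^{-1}o)_o>K$. As there are four indices, we can choose
$i_1,i_2,\dots$ successively so that
\[
\text{(i) }\ (o|q_j)_{p_j}\leq K,\qquad
\text{(ii) }\ (p_{j-1}|q_j)_{p_j}\leq K,\qquad
\text{(iii) }\ (p_j|p_{j+1})_{q_j}\leq K .
\]
Here (ii) is omitted for $j=1$, and (iii) says that
$(t_{i_j}^{-1}o|\ph_jo)_o\leq K$.

By (iii) and \eqref{sum},
\begin{equation}\label{long}
d(p_j,p_{j+1})\geq(p_{j+1}|q_j)_{p_j}\geq\lambda_{i_j}-K .
\end{equation}
With (i) and \ref{hyp}\,(a) this gives $(o|p_{j+1})_{p_j}\leq K+\delta$. Hence
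$d(o,p_{j+1})-d(o,p_j)\geq\lambda_{i_j}-3K-2\delta>0$.

Put $z=\psi o$. In view of (i) it remains to show that $(z|p_j)_{q_j}\leq A$. For
$j=k$ this follows from (iii). Assume it for $j+1$. Then
$(z|q_{j+1})_{p_{j+1}}\geq\lambda_{i_{j+1}}-A>K+\delta$, so (ii) and
\ref{hyp}\,(a) give $(p_j|z)_{p_{j+1}}\leq K+\delta$. By \eqref{sum} and
\eqref{long} we obtain $(z|p_{j+1})_{p_j}\geq\lambda_{i_j}-2K-\delta$.
Hyperbolicity and \eqref{long} now give
$(z|q_j)_{p_j}\geq\lambda_{i_j}-2K-2\delta=\lambda_{i_j}-A$. By \eqref{sum} this
is the claim for $j$.
\end{proof}

In the sequel we write $L=\max_i|t_i|$.

\begin{theorem}\label{dense}
There is $\eta>0$ such that $Z=\{\ph\in G\mid N(\ph)\leq\eta|\ph|\}$ is
negligible.
\end{theorem}

\begin{proof}
Put $b=\#B(L)$ and $\eta=1/(8b)$. Let $T=T_\eta+2\Lambda+\max_iN(t_i)$, with
$T_\eta$ from Proposition~\ref{additive}. Fix $\kappa\in(0,\eta]$ with
$\kappa T\leq\eta$. Let $n$ be large, let $k=\lfloor\kappa n\rfloor$, and let
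$Z_n$ be the set of elements of $Z$ of length $n$. Choose one shortest word for
each of them.

An element $\ph\in Z_n$ and a $k$-element subset $I\subset\{1,\dots,n\}$
determine a factorization $\ph=\ph_0\cdots\ph_k$: cut the chosen word after each
letter whose position lies in $I$. Lemma~\ref{insert} provides an element
$\psi\in B(n+kL)$ and a set of $k$ gates
$\{w_1,\dots,w_k\}\subset\cG(o,\psi o)$.

The map $(\ph,I)\mapsto(\psi,\{w_1,\dots,w_k\})$ is injective. Indeed, the order
of the gates is determined by the numbers $d(o,w_j^-)$. The ordered gates and
$\psi$ determine all $u_j$ and $i_j$, and hence all $\ph_j$. The product of the
$\ph_j$ is $\ph$, and their lengths determine $I$.

By \eqref{N} and Proposition~\ref{additive}, for $n$ large,
\begin{align*}
\#\cG(o,\psi o)\leq N(\psi)
&\leq\sum_jN(\ph_j)+k\big(2\Lambda+\max_iN(t_i)\big)\\
&\leq N(\ph)+\eta n+T(k+1)\ \leq\ 4\eta n .
\end{align*}
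Consequently
\[
\#Z_n\,\binom nk\ \leq\ \#B(n+kL)\,\binom{\lfloor4\eta n\rfloor}{k}
\ \leq\ \#B(n)\;b^k\,(4\eta)^k\binom nk .
\]
Thus $\#Z_n\leq2^{-k}\,\#B(n)$, and $Z$ is negligible by \ref{growth}.
\end{proof}

\section{Generic elements are loxodromic}\label{sec-lox}

This section is not needed for the results on Heegaard splittings.

\begin{theorem}\label{loxodromic}
Let $G$ be a finitely generated group which is not virtually cyclic and which
acts on a geodesic hyperbolic space with a loxodromic WPD element. For every
finite generating set there is $c>0$ such that the elements with
$\tau(\ph)>c|\ph|$ are exponentially generic.
\end{theorem}

\begin{proof}
Take $\eta$ from Theorem~\ref{dense} and put $c=\eta/(4P)$. It suffices to count,
for large $n$, the elements $\ph$ with
\[
|\ph|=n,\qquad N(\ph)>\eta n,\qquad \tau(\ph)\leq cn .
\]
We will show that a definite part of a shortest word for such an element is
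determined by the rest.

\smallskip
\noindent(1) Put $\zeta=\xi(o,\ph o)$ and $\zeta'=\xi(o,\ph^{-1}o)$, so that
$\zeta'(w)=-\zeta(\ph w)$. Consider the overlap
\[
\Omega=\sum_w\min\{|\zeta(w)|,|\zeta(\ph w)|\}.
\]
Let $h=(\ph o|\ph^{-1}o)_o$, and let $\cN$ be the set of gates with
$d(o,w^-)<h-E$. By Lemma~\ref{agree}, the restrictions of $\zeta$ and $\zeta'$ to
$\cN$ differ by at most $\Lambda$ in norm. Hence the restrictions of $\zeta$ to
$\cN$ and to $\ph\cN$ both have norm at most $\Omega+\Lambda$.

Any other gate $w$ in the support of $\zeta$ satisfies $d(o,w^-)\geq h-E$ and
$d(\ph o,w^-)\geq h-E$. The sum of these two distances is at most
$d(o,\ph o)+2E$. So $d(o,w^-)$ lies in a fixed interval of length at most
$\tau(\ph)+2\delta+4E$, by \ref{hyp}\,(c). Lemma~\ref{few}\,(b) yields
\[
N(\ph)\leq2(\Omega+\Lambda)+P\big(\tau(\ph)+2\delta+4E+1\big).
\]
It follows that $\Omega\geq\eta n/3$ for large $n$.

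\smallskip
\noindent(2) Let $1=\gamma_0,\dots,\gamma_n=\ph$ be the vertices of a word
geodesic. Fix $m\geq24\Lambda/\eta$ and put $R=R_m$. By Lemma~\ref{local}\,(b),
the gates $w$ for which $w$ or $\ph w$ is not $R$-close to this geodesic
contribute at most $\eta n/12$ to $\Omega$. So there are at least $\eta n/4$ gates
$w$ such that $w$ is $R$-close to some $\gamma_r$ and $\ph w$ is $R$-close to some
$\gamma_s$.

Fix $\mu>0$ with $8\mu\,\#B(R)<\eta/4$. At most $8(\mu n+1)\,\#B(R)$ of these
gates admit $r\leq\mu n$ or $s\leq\mu n$. For large $n$ we therefore find
$r,s>\mu n$ with $d_S(\ph\gamma_r,\gamma_s)\leq2R$. In other words,
\[
\ph=\gamma_s\,v\,\gamma_r^{-1}\qquad\text{for some } v\in B(2R).
\]
Then $n-s=|v\gamma_r^{-1}|\geq r-2R$, so that $\max\{r,s\}\leq(1-\mu)n+2R$.

\smallskip
\noindent(3) Put $a=\min\{r,s\}$ and $a'=\max\{r,s\}$. The element $\ph$ is
determined by $r$, $s$, $v$, $\gamma_a\in B(a)$ and
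$\gamma_a^{-1}\gamma_{a'}\in B(a'-a)$. By \ref{growth} there are at most
\[
n^2\;\#B(2R)\;C_\epsilon^2\;e^{(\omega+\epsilon)((1-\mu)n+2R)}
\]
possibilities. For small $\epsilon$ the exponential growth rate of this bound is
smaller than $\omega$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{pA}]
For (a) apply the theorem to $\cC(\Sigma)$, see \ref{curves}\,(a). For (b) use the
free factor graph. It is hyperbolic, its loxodromic elements are the fully
irreducible ones, and these are WPD \cite{BFe}. For (c) use a non-elementary
acylindrical action on a hyperbolic space. Its loxodromic elements are WPD
\cite{Os} and Morse \cite{Si}.
\end{proof}

\section{Generic Heegaard splittings have large distance}

Let $\Gamma\leq\Mod$ be finitely generated and contain a term of the Johnson
filtration. By \ref{curves}\,(c), this term contains an element $f$ which is
loxodromic on $\widehat\cC(\Sigma)$. Then $f$ is loxodromic on $X=\cC(\Sigma)$, so
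it is pseudo-Anosov and WPD. The group $\Gamma$ contains all conjugates of $f$ in
$\Mod$, and hence is not virtually cyclic.

Let $o$ be a vertex of $X$ and let $f_1,\dots,f_4$ be $\Gamma$-conjugates of $f$
as in Section~\ref{gates}. Choose $\ell$ so large that (L1) and (L2) hold for
$G=\Mod$, and that
\begin{enumerate}
\item[(L3)] the distance from $o$ to $t_io$ in $\widehat\cC(\Sigma)$ exceeds
$2(E+2\delta+Q)+1$ for each $i$.
\end{enumerate}
This is possible because $E$ does not depend on $\ell$.

In this section $\xi$ and $N$ are those of the full group $\Mod$, while word
lengths and balls refer to $\Gamma$. The function $\xi$ for the group $\Gamma$ is
the restriction of $\xi$ to the gates $(u,i)$ with $u\in\Gamma$, so its norm is at
most $N$. Thus Theorem~\ref{dense} shows that, for some $\eta>0$,
\begin{equation}\label{Gamma}
\{\ph\in\Gamma\mid N(\ph)\leq\eta|\ph|\}\quad\text{is negligible in }\Gamma .
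\end{equation}
Denote by $H_V$ and $H_W$ the stabilizers of $\cD(V)$ and $\cD(W)$ in $\Mod$.

\begin{lemma}\label{disks}
There is $C_1$ such that for all $\ph\in\Mod$, $\alpha\in H_V$ and
$\alpha'\in H_W$:
\begin{enumerate}
\item[(a)] $N(\ph)\leq P\,(d(\ph)+1)+C_1$;
\item[(b)] $N(\alpha)\leq C_1$ and $N(\alpha')\leq C_1$;
\item[(c)] $\|\xi(o,\alpha\ph\alpha'o)-\alpha\,\xi(o,\ph o)\|\leq2C_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first note that $\xi(D,D')=0$ whenever $D$ and $D'$ lie in one handlebody set.
Otherwise there is a gate $w\in\cS(D,D')$. By Lemma~\ref{few}\,(a),
\ref{hyp}\,(b) and \ref{curves}\,(b), both of its ends lie within $E+2\delta+Q$ of
that handlebody set. This contradicts (L3).

Fix $D_V\in\cD(V)$ and $D_W\in\cD(W)$, and put
\[
C_1=4\Lambda+2\|\xi(o,D_V)\|+2\|\xi(o,D_W)\| .
\]
For $D\in\cD(V)$ and $D'\in\ph\cD(W)$, apply Proposition~\ref{cocycle}\,(c) along
the sequence $o,\,D_V,\,D,\,D',\,\ph D_W,\,\ph o$. The second and the fourth step
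contribute nothing, so
\begin{equation}\label{ends}
\|\xi(o,\ph o)-\xi(D,D')\|\leq C_1 .
\end{equation}
If $D$ and $D'$ realize $d(\ph)$, then Lemma~\ref{few}\,(c) gives (a). The
sequence $o,\,D_V,\,\alpha D_V,\,\alpha o$ and its analogue for $W$ give (b). By
\eqref{ends}, both functions in (c) are within $C_1$ of
$\xi(\alpha D_V,\alpha\ph D_W)$.
\end{proof}

To exclude double counting we need many distinct manifolds. As in \cite{HYZ}, we
find them by attaching suitable words to both ends of a gluing map.

\begin{proposition}\label{many}
There is $C_2$ such that $\#\cM(n)\geq C_2^{-1}\,\#B(n)$ for all $n$.
\end{proposition}

\begin{proof}
Fix an integer $J>4C_1$ with $2J>P(2g+1)+C_1$. We may assume $n\geq2JL$. For each
$\chi\in B(n-2JL)$ apply Lemma~\ref{insert} with $k=2J$, with $\ph_J=\chi$, and
with all other $\ph_j$ trivial. The result is an element
\[
\ph=t_{i_1}\cdots t_{i_J}\;\chi\;t_{i_{J+1}}\cdots t_{i_{2J}}\in B(n).
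\]
The set $\cE$ of these elements satisfies
\[
\#\cE\ \geq\ 4^{-2J}\,\#B(n-2JL)\ \geq\ 4^{-2J}\,\#B(n)/\#B(2JL).
\]
Every $\ph\in\cE$ has $N(\ph)\geq2J$, and so $d(\ph)>2g$ by
Lemma~\ref{disks}\,(a). The first $J$ and the last $J$ of the inserted gates show
the following:
\begin{enumerate}
\item[$(\ast)$] Each of $\xi(o,\ph o)$ and $\xi(o,\ph^{-1}o)$ has absolute value
$1$ on at least $J$ gates $(u,i)$ with $u\in B(JL)$.
\end{enumerate}

\smallskip
\noindent(1) \emph{Each double coset $H_V\ph H_W$ contains a uniformly bounded
number of elements of $\cE$.}

Fix $\ph\in\cE$ and suppose that $\ph'=\alpha\ph\alpha'\in\cE$, with
$\alpha\in H_V$ and $\alpha'\in H_W$. Since $J/2>2C_1$, property $(\ast)$ for
$\ph'$ and Lemma~\ref{disks}\,(c) provide $u'\in B(JL)$ and $i$ with
$|\xi(o,\ph o)(\alpha^{-1}u',i)|\geq1/2$. By \eqref{N} and
Lemma~\ref{disks}\,(b), the number $N(\alpha^{-1}u')$ is at most a constant $C_3$
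which depends only on $J$. Hence $(\alpha^{-1}u',i)$ belongs to the finite set
\[
\cU=\{(u,i)\ :\ |\xi(o,\ph o)(u,i)|\geq1/2,\ \ N(u)\leq C_3\}.
\]
Choose $(u,i)\in\cU$ with $h=d(o,uo)$ maximal. By Lemma~\ref{few}\,(a) and
\eqref{sum} we have $(\ph o|uo)_o\geq h-E$. So by Lemma~\ref{agree}, the
restriction of $\xi(o,\ph o)$ to the gates with $d(o,w^-)<h-2E$ has norm at most
$N(u)+\Lambda$. Together with Lemma~\ref{few}\,(b) this gives
\[
\#\cU\leq2(C_3+\Lambda)+P(2E+1).
\]
Thus there are at most $\#\cU\cdot\#B(JL)$ possibilities for $\alpha$.

Translating Lemma~\ref{disks}\,(c) by $\ph'^{-1}$ gives
\[
\|\xi(o,\ph'^{-1}o)-\alpha'^{-1}\xi(o,\ph^{-1}o)\|\leq2C_1 .
\]
So the same argument, applied to the inverses, bounds the number of possibilities
for $\alpha'$.

\smallskip
\noindent(2) \emph{The elements of $\cE$ which give one homeomorphism type lie in
at most four double cosets.}

Let $\ph,\ph'\in\cE$ give homeomorphic manifolds. By \ref{curves}\,(d), the
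homeomorphism can be chosen to match the two Heegaard surfaces. So some
homeomorphism of $\Sigma$, possibly orientation reversing, carries the unordered
pair $\{\cD(V),\ph\cD(W)\}$ to $\{\cD(V),\ph'\cD(W)\}$. An orbit of unordered
pairs under all homeomorphisms of $\Sigma$ gives at most four $\Mod$-orbits of
ordered pairs. The $\Mod$-orbit of $(\cD(V),\ph'\cD(W))$ determines
$H_V\ph'H_W$.

\smallskip
Statements (1) and (2), with the lower bound for $\#\cE$, prove the proposition.
\end{proof}

\begin{theorem}\label{main}
Let $\Gamma$ be $\Mod$, or any finitely generated subgroup which contains a term
of the Johnson filtration. For every finite generating set $S$ of $\Gamma$ there
are $C,c>0$ such that for all $n$:
\begin{enumerate}
\item[(a)] At most $Ce^{-cn}\,\#B(n)$ elements $\ph\in B(n)$ satisfy $d(\ph)<cn$.
\item[(b)] One has $C^{-1}\,\#B(n)\leq\#\cM(n)\leq\#B(n)$.
\item[(c)] With at most $Ce^{-cn}\,\#\cM(n)$ exceptions, a manifold in $\cM(n)$
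is hyperbolic, has Heegaard genus $g$, and has up to isotopy only one Heegaard
surface of genus $g$. This surface has distance at least $cn$.
\end{enumerate}
\end{theorem}

\begin{proof}
After enlarging $C$ we may assume that $n$ is large.

(a) By \eqref{Gamma} and \ref{growth}, all but an exponentially small proportion
of the elements of $B(n)$ satisfy $|\ph|>n/2$ and $N(\ph)>\eta|\ph|$. For these,
Lemma~\ref{disks}\,(a) gives $d(\ph)\geq\eta n/(3P)$.

(b) The lower bound is Proposition~\ref{many}, and the upper bound holds by
definition.

(c) Assume $cn>2g$. If $\ph\in B(n)$ satisfies $d(\ph)\geq cn$, then $M(\ph)$ has
all the stated properties, by \ref{curves}\,(d). So the number of exceptional
manifolds is at most the number of exceptional elements in (a). By (b), this is an
exponentially small proportion of $\#\cM(n)$.
\end{proof}

\end{document}
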